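\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\newcommand{\eps}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\id}{{\rm id}}
\newcommand{\BOX}{\hfill\rule{2mm}{2mm}\bigskip}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{definition}[lemma]{DEFINITION}
\numberwithin{equation}{section}

\begin{document}
\title{Compact Surfaces Dominated by $\CC^2$\\ Without Ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A complex surface $X$ is {\it dominable} by $\CC^2$ when some holomorphic map $\CC^2\to X$ has rank two at one point. Buzzard and Lu \cite{BL} proved that a projective surface of Kodaira dimension less than two is dominable exactly when it contains a Zariski dense entire curve. They left aside the surfaces birational to a K3 surface that is neither elliptic nor Kummer.

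We show here that rank two at one point can be replaced by rank two at {\it every} point, that the map can be taken onto, and that no surface has to be left aside.

\begin{theorem}\label{thm:1}
For a projective surface $X$ of Kodaira dimension less than $2$, the following are equivalent.
\begin{itemize}
\item[\rm (a)] $X$ contains a Zariski dense entire curve.
\item[\rm (b)] $X$ is dominable by $\CC^2$.
\item[\rm (c)] There is a surjective local biholomorphism $\CC^2\to X$.
\item[\rm (d)] Every local biholomorphism from a bidisk to $X$ is a locally uniform limit of local biholomorphisms $\CC^2\to X$.
\end{itemize}
These conditions hold whenever $X$ is birational to a K3 surface.
\end{theorem}

By \cite[theorem 1.2]{BL}, the conditions are therefore also equivalent to $\pi_1(X)$ having an abelian subgroup of finite index. On a K3 surface the Jacobian can even be made constant, and projectivity is not needed.

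\begin{theorem}\label{thm:2}
Let $S$ be any K3 surface and $\Omega\neq0$ a holomorphic $2$-form on $S$. There is a surjective holomorphic map $F:\CC^2\to S$ with $F^*\Omega=dx\wedge dy$. Moreover, every holomorphic map from a bidisk to $S$ satisfying this equation is a locally uniform limit of entire solutions.
\end{theorem}

Section 7 extends theorem \ref{thm:1} beyond the projective case. With the recent classification of class VII surfaces, it shows that (b), (c) and (d) are equivalent for every compact complex surface.

\smallskip

The earlier improvements of \cite{BL} concern the Oka property. Forstneri\v c and L\'arusson \cite{FL} studied it for compact surfaces, Xie and Zhao \cite{XZ} proved that the periods of Oka K3 surfaces are dense, and OpenAI \cite{O1} proved that all K3 surfaces are Oka, hence dominable. An, Du, Guo, Wang and Xie \cite{A1} developed that proof into a local characterization of Oka manifolds.

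A connected Oka surface is a holomorphic image of $\CC^2$ \cite{F2}, but the Oka principle gives no control of the critical set. In equal dimensions this set is a divisor, so a general position argument cannot remove it. Dominating maps without critical points were known for special targets, such as those obtained from fiberwise exponential maps \cite{BL,A2}. The new assertions here are (c), (d) and theorem \ref{thm:2}.

\smallskip

Both theorems follow from a mapping theorem. A {\it strip} in $X$ is a local biholomorphism $h:\{|x|<r\}\times\CC\to X$. Its {\it direction} at $h(0,0)$ is the line spanned by $\partial_yh(0,0)$.

\begin{theorem}\label{thm:3}
Let $X$ be a connected complex surface. Suppose that each point outside a nowhere dense analytic subset lies on two strips with different directions. Then $X$ satisfies (d). If $X$ is compact, it also satisfies (c).

If $X$ has a nowhere vanishing holomorphic $2$-form $\Omega$ and the strips pull $\Omega$ back to $dx\wedge dy$, then the same conclusions hold within the class of maps that pull $\Omega$ back to $dx\wedge dy$.
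\end{theorem}

The plan for passing from local to global comes from \cite{O1}, as presented in \cite{A1}. From there we take the use of expanding strips, of polynomial source coordinates with thin boundary fibers, of corridors and sectors, and of propagation from the boundary of a disk.

The local step in that plan substitutes an arbitrary function for the time variable of a strip, and this creates critical points. Section 3 supplies a replacement. We move along a strip only by amounts that are constant on its leaves, so that Jacobians do not change. Arbitrarily many such moves are then needed, as in Anders\'en--Lempert theory \cite{AL}, and a rapidly growing shear makes room for all of them.

The use of ergodicity of periods in section 6 goes back to Verbitsky \cite{V}. The strips constructed there may overlap with those of \cite{O1}, and we claim no priority for them. No result of \cite{O1} or \cite{A1} is used in the proofs.

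Two questions are not settled here. We do not know whether every connected Oka manifold of dimension $n$ is an unramified image of $\CC^n$. Also, removing the hypothesis on the Kodaira dimension from the implication (a)$\Rightarrow$(b) is the Green--Griffiths conjecture for surfaces.

\smallskip

Section 2 fixes terminology and gives a gluing lemma. Section 3 contains the local construction and section 4 the proof of theorem \ref{thm:3}. Ruled surfaces, elliptic surfaces and tori are treated in section 5, and K3 surfaces in section 6. Section 7 collects the results.

\section{Admissible maps}

Write $\Delta_r=\{|z|<r\}\subset\CC$ and $\omega=dx\wedge dy$. A holomorphic map between open sets of $\CC^2$ is {\it symplectic} if it preserves $\omega$. It need not be injective. We put $\{F,G\}=dF\wedge dG/\omega$.

We treat two settings at once. In the {\it \'etale setting}, $X$ is any complex surface, and a map from an open set of $\CC^2$ to $X$ is {\it admissible} if it is a local biholomorphism. In the {\it symplectic setting}, $X$ carries a nowhere vanishing holomorphic $2$-form $\Omega$, and a holomorphic map $f$ is admissible if $f^*\Omega=\omega$. In both settings admissibility is preserved by composition on the right with symplectic maps.

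\begin{definition}
A {\rm sequence on} an open set $U\subset\CC^2$ is a sequence of admissible maps whose domains eventually contain each compact subset of $U$. An admissible map $f$ on $U_0\subset U$ {\rm prolongs to} $U$ if some sequence on $U$ converges to $f$ locally uniformly on $U_0$.
\end{definition}

By a diagonal argument, to prolong $f$ to $U$ it is enough to prolong better and better approximations of $f$ to larger and larger parts of $U$. We use this freely.

We need the splitting theorem of Forstneri\v c \cite[theorem 4.1]{F1}. Let $A,B\subset\CC^2$ be compact, let $A\cup B$ have a basis of Stein neighborhoods, and let $\ol{A\setminus B}\cap\ol{B\setminus A}=\emptyset$. Suppose that injective holomorphic maps $\gamma_k$ tend to the identity on a neighborhood of $A\cap B$. Then for large $k$ there are injective holomorphic maps $\alpha_k,\beta_k$, tending to the identity on fixed neighborhoods of $A$ and $B$, with $\gamma_k\circ\alpha_k=\beta_k$ on a fixed neighborhood of $A\cap B$.

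\begin{lemma}\label{lem:glue}
Let $U=D\times Q$, where $D\subset\CC$ is a simply connected domain and $Q\subset\CC$ is open. Let $U=U'\cup U''$ be an open cover. Suppose that sequences $F_k$ on $U'$ and $G_k$ on $U''$ converge on $U'\cap U''$ to the same admissible map. If $F_k$ converges to an admissible map $f$ on an open set $U_0\subset U'$, then $f$ prolongs to $U$.
\end{lemma}

\pf Let $K\subset U$ be a compact product whose first factor is a closed Jordan domain. Choose a continuous $\mu:K\to[0,1]$ equal to $0$ on $K\setminus U''$ and to $1$ on $K\setminus U'$. Put $A=\{\mu\le2/3\}$ and $B=\{\mu\ge1/3\}$.

By local inversion, $F_k=G_k\circ\gamma_k$ near $A\cap B$ with $\gamma_k\to\id$. The maps $F_k\circ\alpha_k$ and $G_k\circ\beta_k$ therefore define a local biholomorphism $H_k$ on a fixed neighborhood of $K$, and $H_k\to f$ on $U_0\cap K$.

In the symplectic setting, $H_k^*\Omega=J_k\omega$, where $J_k$ is the Jacobian of $\alpha_k$ or $\beta_k$. Hence $J_k\to1$ near $K$. The map $\theta_k=(x_0+\int_{x_0}^xJ_k\,dx,\ y)$ tends to the identity, and we replace $H_k$ by $H_k\circ\theta_k^{-1}$. \BOX

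\begin{definition}
A line $\ell\subset T_qX$ is {\rm complete} if there is an admissible map $h:\Delta_r^2\to X$ that prolongs to $\Delta_r\times\CC$, with $h(0)=q$ and $\partial_yh(0)\in\ell$. We write $G(X)$ for the set of points with at least two complete lines.
\end{definition}

Translating $h$ gives a holomorphic field of complete lines near $q$, so $G(X)$ is open. The direction of an admissible strip is complete.

\begin{lemma}\label{lem:darboux}
Let $f$ be admissible near $0$ and let $\ell$ be a complete line at $f(0)$. There are coordinates $(a,u)$ centered at $0$, with $da\wedge du=\omega$ and $df_0(\ker da)=\ell$, such that $f\circ(a,u)^{-1}$ prolongs from some bidisk $\Delta_\varrho^2$ to $\Delta_\varrho\times\CC$.
\end{lemma}

\pf Take $h$ as in the definition and put $(a,u_0)=h^{-1}\circ f$. In the symplectic setting let $u=u_0$. In the \'etale setting choose any $u$ with $u(0)=0$ and $da\wedge du=\omega$. Then $u_0=\Psi(a,u)$ with $\partial_u\Psi\ne0$. Approximating $\log\partial_u\Psi$ by polynomials and integrating, we approximate $(a,\Psi(a,u))$ by local biholomorphisms of $\Delta_\varrho\times\CC$ into itself. \BOX

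\section{Prolonging tubes}\label{sec:tubes}

A {\it tube} is a map
$$T(x,y)=\Big(\psi(y)+\frac{x}{\varphi'(y)},\ \varphi(y)\Big),$$
where $\varphi,\psi$ are holomorphic on an open set of $\CC$ and $\varphi'$ has no zeros. Tubes are symplectic, and a composition of tubes is a tube.

\begin{definition}
Let $f:W\to X$ be admissible. An open set $V'\subset W$ is {\rm free} for $f$ if it has the following property. Let $\Sigma\subset\CC$ be a Jordan domain with real analytic boundary, $I\subset\partial\Sigma$ a compact arc, and $T$ a tube defined for $y$ near $I$ with $T(\ol\Delta_r\times I)\subset V'$. Then, for all small neighborhoods $E$ of $I$, the map $f\circ T$ prolongs from $\Delta_r\times(E\setminus\ol\Sigma)$ to $\Delta_r\times(E\cup\Sigma)$.
\end{definition}

\begin{prop}\label{prop:free}
Let $f$ be admissible near $p$. If there are two complete lines at $f(p)$, neither containing $\partial_xf(p)$, then $p$ has a free neighborhood.
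\end{prop}

The proof occupies the rest of this section. Take $p=0$. Lemma \ref{lem:darboux} gives coordinates $(a_i,u_i)$, $i=1,2$, and sequences $h_{i,k}$ on $\Delta_\varrho\times\CC$ converging on $\Delta_\varrho^2$ to $f\circ(a_i,u_i)^{-1}$. At the origin, $da_1\wedge da_2\ne0$ and $\partial_xa_i\ne0$. Let $V$ be a neighborhood of $0$ that $(a_1,a_2)$ maps biholomorphically onto a bidisk $\Delta_\rho^2$, so small that $(a_i,u_i)(V)\subset\Delta_\varrho^2$.

Two symplectic maps $g,g':N\to V$ are {\it adjacent} if, for $i=1$ or $i=2$,
$$a_i\circ g=a_i\circ g'\quad\mbox{and}\quad\partial_x(a_i\circ g)\ \mbox{has no zeros on }N.$$
A {\it chain} is a finite sequence of maps in which consecutive terms are adjacent.

Given $\Sigma$ and $I$, let $\tau$ map $\Sigma$ conformally onto the right half plane, with its pole on $\partial\Sigma\setminus I$. It extends across $I$ by reflection. We use only neighborhoods $E$ of $I$ that $\tau$ maps biholomorphically onto thin rectangles around $\tau(I)$. Thus ${\rm Re}\,\tau<0$ on $E\setminus\ol\Sigma$.

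\subsection{Preparatory lemmas}

\begin{lemma}\label{lem:wall}
Let $\varphi_0=\rho_0e^{-\lambda\tau}$ with $0<\rho_0<\rho$ and $\lambda>0$. Let $r<r'$, and let $g_0,\dots,g_M:\Delta_{r'}\times E\to V$ be a chain with
$$(a_1,u_1)\circ g_M=\big(\varphi_0(y),\,-x/\varphi_0'(y)\big).$$
Then $f\circ g_0$ prolongs from $\Delta_r\times(E\setminus\ol\Sigma)$ to $\Delta_r\times(E\cup\Sigma)$.
\end{lemma}

\pf Fix an open set $Q\Subset E\cup\Sigma$ and radii $r<r_0<r_1<\dots<r_{2M+1}<r'$. For large $n$ put
$$z=x+e^{n\tau(y)},\qquad\Phi(x,y)=(z,y).$$
The map $\Phi$ is symplectic. Cover $\Delta_r\times Q$ by its subsets
$$O_0=\{|z|<r_1\},\quad O_j=\{r_{2j-2}<|z|<r_{2j+1}\},\quad O_{M+1}=\{|z|>r_{2M}\},$$
where $1\le j\le M$. Only consecutive sets meet, and their intersections are $B_j=O_j\cap O_{j+1}=\{r_{2j}<|z|<r_{2j+1}\}$.

On $O_0\cup\dots\cup O_M$ we have ${\rm Re}\,\tau\le C/n$. So for large $n$ the variable $y$ stays there in a fixed compact subset of $E$, and all the maps $g_j\circ\Phi$ are defined. We construct a sequence on each $O_j$ so that the two sequences defined on $B_j$ both converge to $f\circ g_j\circ\Phi$.

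On $O_0$ take the constant sequence $f\circ g_0\circ\Phi$. On $O_{M+1}$ take $h_{1,k}(\varphi_0(y),-z/\varphi_0'(y))$, which makes sense because $|\varphi_0|<\rho$ on $E\cup\Sigma$.

Now let $1\le j\le M$, and let $b=a_i\circ g_{j-1}=a_i\circ g_j$ be the function given by adjacency. On $O_j$ put
$$A=b\circ\Phi,\qquad v=u_i\circ g_j\circ\Phi,\qquad v'=u_i\circ g_{j-1}\circ\Phi.$$
Then $dA\wedge dv=dA\wedge dv'=\omega$. The function $s=n\tau(y)-\log(1-x/z)$ is holomorphic on $O_j$, with $e^s=z$ and $\tau(y)=s/n+O(1/n)$. Hence
$$A=c_n(s)+O(1/n),\qquad\mbox{where}\quad c_n(s)=b\big(e^s,\tau^{-1}(s/n)\big).$$
On disks of a fixed radius about the values of $s$, the functions $c_n$ are uniformly bounded, and $c_n'=e^s\partial_xb+O(1/n)$ is bounded away from zero. So for large $n$ there is a unique holomorphic function $\sigma$ on $O_j$ with
$$c_n(\sigma)=A,\qquad\sigma=s+O(1/n).$$
In particular $d\sigma\wedge dA=0$.

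Since ${\rm Re}\,\sigma=\log|z|+O(1/n)$, the sets $\sigma(B_{j-1})$ and $\sigma(B_j)$ lie in disjoint compact rectangles. Fix $n$. By Runge's theorem there are polynomials $\chi_k$ tending to $1$ on the first rectangle and to $0$ on the second. The map
$$\big(A,\ v+\chi_k(\sigma)(v'-v)\big):O_j\to\Delta_\varrho\times\CC$$
is symplectic, because $d\sigma$ and $d(v'-v)$ are multiples of $dA$. Composing it with $h_{i,\nu(k)}$, where $\nu(k)$ grows fast enough, gives the required sequence on $O_j$.

Apply lemma \ref{lem:glue} to the union of the even $O_j$ and the union of the odd $O_j$. It shows that $f\circ g_0\circ\Phi$ prolongs from $O_0$ to $\Delta_r\times Q$. As $n\to\infty$, the map $\Phi$ tends to the identity where ${\rm Re}\,\tau<0$, and $O_0$ eventually contains each compact subset of $\Delta_r\times(Q\setminus\ol\Sigma)$. Since $Q$ was arbitrary, the lemma follows. \BOX

For symplectic maps $g,g':N\to V$, write $g\leadsto g'$ if, on each $N'\Subset N$, there are chains from $g$ to $g'\circ\alpha$ with $\alpha:N'\to N$ symplectic and arbitrarily close to the identity. This relation is transitive. Indeed, choose the second chain first. On a slightly smaller set, it remains a chain after composition with any symplectic $\alpha$ close enough to the identity.

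\begin{lemma}\label{lem:path}
Let $g_t:N\to V$, $0\le t\le1$, be a smooth path of symplectic maps such that $\partial_x(a_1\circ g_t)$ and $\partial_x(a_2\circ g_t)$ have no zeros. Let $H_t$ be a Hamiltonian of the field $\xi_t=(dg_t)^{-1}\partial_tg_t$. Suppose that for each $t$ there are holomorphic functions $F_1,F_2$ on $N$ such that
\begin{itemize}
\item[\rm (i)] $dF_i\wedge d(a_i\circ g_t)=0$ for $i=1,2$, and $\{F_1,F_2\}$ has no zeros;
\item[\rm (ii)] $H_t/\{F_1,F_2\}$ is a locally uniform limit of polynomials in $F_1,F_2$.
\end{itemize}
Then $g_0\leadsto g_1$.
\end{lemma}

\pf We have $\{F_1^k,F_2^l\}=kl\,F_1^{k-1}F_2^{l-1}\{F_1,F_2\}$. By (ii), $\xi_t$ is therefore a limit of linear combinations of commutators of the Hamiltonian fields of the functions $F_1^k$ and $F_2^l$.

Divide $[0,1]$ into intervals $[t_j,t_{j+1}]$ of length $\delta$. The estimates below hold on fixed compact neighborhoods of $\ol{N'}$, uniformly in $j$. Write $g_{t_{j+1}}=g_{t_j}\circ\theta_j$, with $\theta_j=\id+\delta\xi_{t_j}+O(\delta^2)$.

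Choose a combination of commutators within $\delta$ of $\xi_{t_j}$. By the product formulas for sums and commutators (see \cite[section 4.8]{F3}), its flow up to time $\delta$ is approximated arbitrarily well by compositions of short flows of the Hamiltonians $F_1^k,F_2^l$, with complex times. We obtain such a composition $w_j=\theta_j+O(\delta^2)$, all of whose partial compositions are $\id+O(\delta)$.

Put $\alpha_0=\id$ and $\alpha_{j+1}=\theta_j^{-1}\circ w_j\circ\alpha_j$. Each step moves points by $O(\delta^2)$, so $\alpha_j=\id+O(\delta)$ for all $j$. Pass from $g_{t_j}\circ\alpha_j$ to
$$g_{t_j}\circ w_j\circ\alpha_j=g_{t_{j+1}}\circ\alpha_{j+1}$$
by inserting the factors of $w_j$ one at a time. By (i), each factor preserves $a_1\circ g_{t_j}$ or $a_2\circ g_{t_j}$. Every intermediate map is $O(\delta)$ close to $g_{t_j}$. For small $\delta$, the Cauchy estimates thus give the nonvanishing required for adjacency on $N'$. \BOX

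\subsection{Proof of proposition \ref{prop:free}}

{\bf The neighborhood.} Let $\iota$ be the symplectic germ defined by $(a_1,u_1)\circ\iota=(y,-x)$. Let $S_c$ be the time $c$ flow of the Hamiltonian $a_2^2$. It fixes $0$ and preserves $a_2$. Call a germ $k$ {\it transverse} where $\partial_x(a_1\circ k)$ and $\partial_x(a_2\circ k)$ are both nonzero.

The function $\partial_x(a_2\circ S_c\circ\iota)=\partial_x(a_2\circ\iota)$ is nonzero at the origin. The function $\partial_x(a_1\circ S_c\circ\iota)$ vanishes identically for $c=0$, and at the origin it is a nonzero constant times $c$. Dividing it by $c$, we see that all the germs $S_c\circ\iota$, $0<c\le1$, are transverse on one neighborhood of $0$.

Join $S_1\circ\iota$ to the identity by a smooth path $k_t$ of symplectic germs that fix $0$ and are transverse at $0$. To do so, first rescale to the linear part. Then use the connectedness of the set of matrices in ${\rm SL}_2(\CC)$ whose first column avoids two given lines.

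Shrink $V$ so that the fields $\partial_tk_t\circ k_t^{-1}$ have Hamiltonians on $V$. Let $V'=\Delta_{\rho'}^2$ be so small that the maps $S_c\circ\iota$ $(0\le c\le1)$ and $k_t$ send $V'$ into a compact subset of $V$, and that the transversality statements above hold on $V'$. We claim that $V'$ is free.

\smallskip
\noindent{\bf A path of tubes.} Let $\Sigma,I,T$ be given, and choose $r''>r$ with $T(\ol\Delta_{r''}\times I)\subset V'$. This inclusion says that
\begin{equation}\label{eq:small}
|\varphi|<\rho',\qquad|\psi|+r''/|\varphi'|<\rho'\qquad\mbox{on }I.
\end{equation}
Let $T_0=(x/\varphi_0',\varphi_0)$, where $\varphi_0=(\rho'/2)e^{-\lambda\tau}$ and $\lambda$ is large. We join $T$ to $T_0$ through tubes satisfying (\ref{eq:small}).

First shrink $\psi$ to zero. Parametrize $I$ by arc length, so that $\varphi$ is a curve in $\Delta_{\rho'}$ of speed greater than $r''/\rho'$. Continue it smoothly, with the same lower bound on the speed, until it runs around the circle of radius $\rho'/2$ in the same sense as $\varphi_0$. Slide the parameter interval onto this last part, and then interpolate the two angle functions linearly.

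Approximate the resulting path, in $C^1$ along $I$, by a polynomial in $t$ and $\tau$, and restore its endpoints by a correction affine in $t$. This gives a smooth path of tubes $T_t=(\psi_t+x/\varphi_t',\varphi_t)$ from $T_0$ to $T_1=T$, satisfying (\ref{eq:small}) on a common neighborhood $E_2$ of $I$. Take neighborhoods $E\Subset E_1\Subset E_2$ of $I$, and put $N=\Delta_{r''}\times E_1$.

\smallskip
\noindent{\bf The chain.} We show that, for small $c>0$,
\begin{equation}\label{eq:chain}
\iota\circ T_0\ \leadsto\ S_c\circ\iota\circ T_0\ \leadsto\ S_c\circ\iota\circ T\ \leadsto\ S_1\circ\iota\circ T\ \leadsto\ T\quad\mbox{on }N.
\end{equation}
A tube sends $\partial_x$ to a nonzero multiple of $\partial_x$, so composition with it preserves transversality. The first and third pairs in (\ref{eq:chain}) are adjacent, since they share $a_2$.

For the last step apply lemma \ref{lem:path} to $g_t=k_t\circ T$, with $F_i=a_i\circ g_t$. Both $H_t$ and $\{F_1,F_2\}$ are pulled back from the bidisk $V$, so (ii) holds.

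For the second step take $g_t=S_c\circ\iota\circ T_t$. Define a local biholomorphism $\Pi_t:E_2\times\Delta_\rho\to V$ by $(a_1,a_2)\circ\Pi_t(\eta,b)=(\varphi_t(\eta),b)$. Then
$$\iota\circ T_t=\Pi_t\circ\Lambda_t,\qquad\Lambda_t=(y,\ a_2\circ\iota\circ T_t).$$
The map $\Lambda_t$ has a left inverse $\Gamma_t:E_2\times\Delta_\rho\to\CC\times E_2$, given by
$$y=\eta,\qquad x=-\varphi_t'(\eta)\big(u_1\circ\Pi_t+\psi_t(\eta)\big).$$
Choose a product $P\Subset E_2\times\Delta_\rho$ of simply connected domains in which all the sets $\Lambda_t(N)$ lie with a uniform margin. For small $c$, the map $S_c$ lifts through $\Pi_t$ to a map $\tilde S$ close to the identity near $\ol P$. Put $(F_1,F_2)=\tilde S\circ\Lambda_t$. Then $g_t=\Pi_t\circ(F_1,F_2)$, which gives (i) and shows that $\{F_1,F_2\}$ is pulled back from $P$.

The field $\xi_t=(dT_t)^{-1}\partial_tT_t$ is defined on all of $\CC\times E_2$, and so is $H_t$. Thus $H_t$ is also pulled back from $P$, being equal to $H_t\circ\Gamma_t\circ\tilde S^{-1}\circ(F_1,F_2)$. Runge's theorem on $P$ gives (ii), and (\ref{eq:chain}) is proved.

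For $r<r'<r''$ we now have chains on $\Delta_{r'}\times E$ joining $T\circ\alpha$ to $\iota\circ T_0$, with $\alpha$ arbitrarily close to the identity. Apply lemma \ref{lem:wall} and let $\alpha\to\id$. \BOX

\section{The mapping theorem}

\subsection{Annuli and disks}

\begin{prop}\label{prop:annulus}
Let $f:W\to X$ be admissible and let $A=\{r_1\le|y|\le r_2\}$. Let $T$ be a tube defined for $y$ near $A$, with $T(\ol\Delta_r\times A)\subset W$. Suppose that each fiber $T(\ol\Delta_r\times\{y\})$, $|y|=r_2$, lies in a free set. Then $f\circ T$ prolongs from $\Delta_r\times{\rm int}\,A$ to $\Delta_r\times\{|y|>r_1\}$.
\end{prop}

\pf Fix $R>r_2$ and $r'<r$. Divide the outer circle of $A$ into short arcs $[y_j,y_{j+1}]$. We may assume that the $j$th arc lies in a disk $U_j$ such that $T(\ol\Delta_r\times\ol U_j)$ is contained in a free set $V_j$. Let $\ell_j$ be the radial segment from $y_j$ to the circle $|y|=R+1$.

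Extend the identity of $A$ along each $\ell_j$ to a smooth curve of unit speed that stays in $U_{j-1}\cap U_j$. By Mergelyan's theorem, applied to the derivative, this map is approximated in $C^1$ by a function $\theta$ holomorphic near $A\cup\bigcup\ell_j$. We may assume that $|\theta'|>r'/r$. Then
$$T'=T\circ\big(x/\theta'(y),\ \theta(y)\big)$$
is a tube. For $y$ near $J_j=\ell_j\cup[y_j,y_{j+1}]\cup\ell_{j+1}$, it sends $\ol\Delta_{r'}\times\{y\}$ into $V_j$.

Let $P_j$ be the open sector bounded by $J_j$ and the circle $|y|=R+1$. Let $\Sigma_j\Subset P_j$ be the image of a large concentric disk under a Riemann map of $P_j$. If this disk is large enough, then $(P_j\setminus\Sigma_j)\cap\ol\Delta_R$ is close to $J_j$, and so is a compact arc $I_j\subset\partial\Sigma_j$ containing $\partial\Sigma_j\cap\ol\Delta_R$. Freeness of $V_j$ gives a neighborhood $E_j\subset P_j$ of $I_j$ and a sequence on $\Delta_{r'}\times(E_j\cup\Sigma_j)$ converging to $f\circ T'$ over $E_j\setminus\ol\Sigma_j$.

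By lemma \ref{lem:glue}, these sequences and the map $f\circ T'$, taken over the complement of $\bigcup\ol\Sigma_j$, prolong $f\circ T'$ from $\Delta_{r'}\times{\rm int}\,A$ to $\Delta_{r'}\times\{r_1<|y|<R\}$. Finally let $\theta\to\id$ on $A$, $r'\to r$ and $R\to\infty$. \BOX

\begin{prop}\label{prop:disk}
Let $\gamma:\ol\Delta_1\to X$ be an embedded holomorphic disk with $\gamma(\partial\Delta_1)\subset G(X)$. Then $\CC\gamma'(0)$ is complete and $\gamma(\ol\Delta_1)\subset G(X)$.
\end{prop}

\pf The disk has a Stein neighborhood \cite{Si}, hence a holomorphic tubular neighborhood. So $\gamma=f(0,\cdot)$ for a local biholomorphism $f$. In the symplectic setting, where $f^*\Omega=g\omega$, we make $f$ admissible by using $\int_0^xg\,dx$ as the first coordinate.

Cover the boundary circle by finitely many arcs, each carrying two distinct holomorphic fields of complete lines. In the coordinates $(x,y)$ these lines trace out a set of measure zero in $\PP^1$. Choose $[1:c]$ outside this set and put $\tilde f(x,y)=f(x,y+cx)$.

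By proposition \ref{prop:free}, each point of $\{0\}\times\partial\Delta_1$ has a neighborhood free for $\tilde f$. Apply proposition \ref{prop:annulus} with $T=\id$ and $r$ small, and then lemma \ref{lem:glue}. We find that $\tilde f$ prolongs from $\Delta_r\times\Delta_1$ to $\Delta_r\times\CC$. Hence $\CC\gamma'(0)$ is complete.

Since $G(X)$ is open, the same applies to the disk $y\mapsto f(\eta y,y)$ for small $\eta\ne0$. This gives a second complete line at $\gamma(0)$. Any other interior point can be moved to the center. \BOX

\begin{cor}\label{cor:thin}
If $U\subset X$ is open, $Z\subset U$ is a nowhere dense analytic subset and $U\setminus Z\subset G(X)$, then $U\subset G(X)$. If $G(X)=X$, then every tangent line is complete, and the domain of every admissible map is covered by free sets.
\end{cor}

\pf Through a point of $Z$ there is a small disk with boundary off $Z$. If $G(X)=X$, apply proposition \ref{prop:disk} to small disks in all directions, and then use proposition \ref{prop:free}. \BOX

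\subsection{Approximation}

\begin{prop}\label{prop:main}
Suppose that $G(X)=X$, and let $D\subset\CC$ be a simply connected domain. Every admissible map $f:D\times\Delta_\rho\to X$ prolongs to $D\times\CC$.
\end{prop}

\pf Let $D_0\Subset D$ be a Jordan domain and let $\rho_0<\rho$. It is enough to prolong $f$ from $D_0\times\Delta_{\rho_0}$ to $D_0\times\CC$. After a linear symplectic rescaling, $\rho_0=1$.

Let $m(t)=t+O(1)$ map $\{|t|>r_0\}$ conformally onto $\CC\setminus\ol D_0$. Choose $r_0<r_1<r_2$ with $m(\{r_0<|t|\le r_2\})\subset D$. For a large integer $n$ put $z=x+y^n$ and $\Phi_n=(z,y)$. Cover $D_0\times\CC$ by its subsets
$$U'=\big\{z\notin m(\{|t|\ge r_2\})\big\},\qquad U''=\big\{z\in m(\{|t|>r_1\})\big\}.$$
On $U'$ we have $|y|\le C^{1/n}<\rho$, so $f\circ\Phi_n$ is defined there.

For $x\in\ol D_0$, the function $(m(t)-x)/t$ has no zeros on $\{|t|>r_0\}$ and equals $1$ at infinity. It therefore has a logarithm $L(x,t)$, with $|L|\le C/|t|$ for $|t|\ge r_1$. On $U''$ let $t=m^{-1}(z)$, so that $y^n=te^L$. With $\varphi(\zeta)=m(\zeta^n)$, define
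$$\zeta=ye^{-L/n},\qquad p=\varphi'(\zeta)(\zeta-y)=n\,t\,m'(t)\,(1-e^{L/n}).$$
Then $\zeta^n=t$, and $|p|<P$ for a constant $P$ independent of $n$.

Let $J(x,y)=(y,-x)$, and let $T$ be the tube $T(p,\zeta)=(-\zeta+p/\varphi'(\zeta),\varphi(\zeta))$. On $U''$ we have
$$\Phi_n=J\circ T\circ(p,\zeta).$$
In particular the map $(p,\zeta)$ is symplectic.

Over the annulus $A=\{r_1\le|\zeta|^n\le r_2\}$, the fibers $T(\ol\Delta_P\times\{\zeta\})$ have diameter $O(1/n)$. They lie within $O(1/n)$ of $\partial\Delta_1\times m(\{r_1\le|t|\le r_2\})$, which is a fixed compact subset of the domain of $f\circ J$. By corollary \ref{cor:thin}, for large $n$ each fiber lies in a set free for $f\circ J$.

Proposition \ref{prop:annulus} gives a sequence on $\Delta_P\times\{|\zeta|^n>r_1\}$ converging to $f\circ J\circ T$ over ${\rm int}\,A$. Composed with $(p,\zeta)$, it is a sequence on $U''$ converging to $f\circ\Phi_n$ on $U'\cap U''$. By lemma \ref{lem:glue}, $f\circ\Phi_n$ prolongs from $U'$ to $D_0\times\CC$. Since $\Phi_n\to\id$ on $D_0\times\Delta_1$, we are done. \BOX

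\begin{theorem}\label{thm:runge}
Let $X$ be connected, with $G(X)=X$. Every admissible map from a bidisk to $X$ is a locally uniform limit of admissible maps $\CC^2\to X$. If $X$ is compact, there is a surjective admissible map $\CC^2\to X$.
\end{theorem}

\pf Apply proposition \ref{prop:main}, exchange the variables by $J$, and apply it again. This shows that every admissible map on a bidisk prolongs to $\CC^2$. Repeat along an exhaustion by bidisks, with summable errors in a complete metric. The limit is an entire map close to the given one, and it is admissible by Hurwitz's theorem.

Now let $X$ be compact. We use the following consequence of compactness: if a local biholomorphism maps onto $X$, then so does every holomorphic map close enough to it on a suitable compact set. By Forn\ae ss and Stout \cite{FS}, some local biholomorphism maps the bidisk onto $X$. This settles the \'etale setting.

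In the symplectic setting, the \'etale case gives a local biholomorphism $\pi:\CC^2\to X$ with $\pi(\ol\Delta_R^2)=X$ for some $R$. Write $\pi^*\Omega=g\,\omega$. There are $\eps,\delta>0$ such that, for $|z|,|w|\le R+3$ and $1/2\le|c|\le2$, the solution of
$$Y'(y)=\frac1{c\,g(z,Y(y))},\qquad Y(0)=w$$
exists on $\Delta_\eps$, and its image contains the disk of radius $\delta$ about $w$.

Choose a finite $\delta/2$-dense set $\{w_j\}$ in $\ol\Delta_R$. Take disjoint closed disks of radius $R+1$ with real centers $c_j$, and join consecutive disks by long real segments. On the $j$th disk put $(\varphi,\psi)=(x-c_j,w_j)$. Extend smoothly over the segments so that $|\varphi'|=1$ and $|\varphi|,|\psi|\le R+2$. Replace $\varphi,\psi$ by close $C^1$ polynomial approximations, and let $D$ be a thin simply connected neighborhood of the disks and segments.

Let $Y(x,\cdot)$ solve the equation above with $(z,w,c)=(\varphi(x),\psi(x),\varphi'(x))$. Then $\pi(\varphi(x),Y(x,y))$ is an admissible map on $D\times\Delta_\eps$. It is onto, because the image of $(\varphi,Y)$ contains $\ol\Delta_R^2$. By proposition \ref{prop:main} it prolongs to $D\times\CC$.

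If $\mu$ is a Riemann map of $D$, then $(\mu(x),y/\mu'(x))$ identifies $D\times\CC$ symplectically with $\Delta_1\times\CC$. We thus obtain a surjective admissible map from a bidisk, and the first part of the theorem finishes the proof. \BOX

Theorem \ref{thm:3} follows from corollary \ref{cor:thin} and theorem \ref{thm:runge}.

\section{Ruled surfaces, elliptic surfaces and tori}

This section is in the \'etale setting. Let $X$ be obtained from $X_0$ by finitely many blow-ups, with centers over a finite set $F\subset X_0$. Then $X_0\setminus F$ is the complement of a curve in $X$. By corollary \ref{cor:thin}, to prove $G(X)=X$ it is enough to show that $G(X_0\setminus F)$ contains the complement of a nowhere dense analytic subset.

\begin{lemma}\label{lem:fibered}
Let $\pi:\CC^2\to X_0$ be a local biholomorphism whose image contains the complement of a nowhere dense analytic subset. Suppose that $B=\pi^{-1}(F)$ projects onto a closed discrete subset $\Lambda$ of the $x$-axis. Then $G(X)=X$.
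\end{lemma}

\pf Let $(x_0,y_0)\in\CC^2$ with $x_0\notin\Lambda$. This point lies on a vertical strip avoiding $B$. Since $B$ is closed and discrete, interpolation gives entire functions $\sigma,g$ such that $\sigma(x_0)=y_0$ and, for each $\lambda\in\Lambda$, the disk $\{\lambda\}\times(\sigma(\lambda)+e^{g(\lambda)}\Delta_1)$ avoids $B$. Then $(a,u)\mapsto(u,\sigma(u)+ae^{g(u)})$ is a second strip avoiding $B$, in a different direction. By corollary \ref{cor:thin}, $G(\CC^2\setminus B)=\CC^2\setminus B$. Finally, $\pi$ carries complete lines to complete lines. \BOX

\begin{prop}\label{prop:easy}
We have $G(X)=X$ if $X_0$ is $\PP^2$, a ruled surface over a curve of genus at most one, a relatively minimal compact elliptic surface whose base orbifold has Euler characteristic $\chi\ge0$, or a complex torus.
\end{prop}

\pf For $\PP^2$, use an affine chart in lemma \ref{lem:fibered}. For a ruled surface, remove a section and pull back by $\CC\subset\PP^1$ or by the universal covering of the base. The resulting affine bundle is $\CC^2$, and the lemma applies.

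For an elliptic surface we use the map from the proof of \cite[theorem 3.9]{BL}. After at most two fibers are removed, an orbifold covering of the base by $\CC$ gives an unramified covering of the surface that has a section. The fiberwise exponential is a local biholomorphism from a trivial line bundle over $\CC$ to this covering. The composite $\pi$ covers all but finitely many fibers and satisfies the hypotheses of the lemma.

For a torus, choose $3|F|+3$ characters $\chi:X_0\to\RR/\ZZ$, any four of which are linearly independent. The real hyperplane $\ker d\chi$ contains exactly one complex line. If $\chi(q)\notin\chi(F)$, then the translates of this line near $q$ form a strip avoiding $F$.

Any four of the characters have only finitely many common zeros. So for $q$ outside a finite set, at least three of them satisfy $\chi(q)\notin\chi(F)$. The real covectors vanishing on a complex line form a plane, so these three give at least two directions. \BOX

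\section{K3 surfaces}

\begin{prop}\label{prop:K3}
Let $S$ be a K3 surface and $F\subset S$ a finite set. Then $G(S\setminus F)=S\setminus F$ in the \'etale setting, and $G(S)=S$ in the symplectic setting.
\end{prop}

\subsection{Projective K3 surfaces}

If $S$ is elliptic, the first assertion follows from the proof of proposition \ref{prop:easy}. For the map $\pi$ used there, $\pi^*\Omega=g\,\omega$, where $g$ is doubly periodic in $y$ for general $x$. So $g$ depends only on $x$. Rescaling $y$ makes $\pi$ symplectically admissible, and corollary \ref{cor:thin} gives the second assertion.

Let $S$ be projective and not elliptic. By the theorem of Bogomolov and Mumford (see \cite{MM} or \cite[chapter 13]{H}), there is a smooth proper family ${\cal E}\to B$ of genus one curves over an affine curve, with a dominant morphism $e:{\cal E}\to S$. The form $e^*\Omega$ can vanish only along whole fibers. After shrinking $B$, the map $e$ is therefore \'etale and avoids $F$. Exponentiating and rescaling as above gives a symplectically admissible strip in $S\setminus F$ along each fiber.

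Over a Zariski open set, $e$ is a finite unramified covering. Suppose that its sheets all gave the same direction at a general point. Then exactly one curve of the family would pass through a general point, and the curves would form a pencil. This pencil would have no base point, since $e$ has finite fibers, and $S$ would be elliptic. Hence there are two directions outside a proper algebraic subset, and corollary \ref{cor:thin} applies.

\subsection{Non-projective K3 surfaces}

Such a surface may contain no curves. We construct strips by smoothing infinite chains of rational curves that lie on a nearby projective surface. See \cite{H} for the lattice theory and Torelli theorems used below.

\begin{lemma}\label{lem:model}
Let $S$ be a non-projective K3 surface. There is a K3 surface $S_0$ with the following properties.
\begin{itemize}
\item[\rm (i)] It contains smooth rational curves $A_1,A_2,A_3,B_1,B_2,B_3$, with $A_i\cdot B_j=1$ and all other pairs disjoint, whose sum $D$ is ample.
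\item[\rm (ii)] Put $\gamma_1=A_1+B_1+A_2+B_2$, $\gamma_2=A_1+B_1+A_3+B_2$ and $\gamma_3=A_1+B_1+A_2+B_3$. In the Kuranishi family $(S_t,\Omega_t)$ of $S_0$ there are arbitrarily small $t$ for which $S_t\cong S$ and $0$ is a convex combination of the three numbers $\int_{\gamma_i}\Omega_t$.
\end{itemize}
\end{lemma}

\pf Let $\Lambda$ be the K3 lattice and $P\subset\Lambda_\RR$ the period plane of $S$. As $S$ is not projective, $P\cap\Lambda$ has rank at most one. We use the description of orbit closures derived from Ratner's theorem in \cite{V} and its erratum:
\begin{itemize}
\item if $P\cap\Lambda=0$, the $O(\Lambda)$-orbit of $P$ is dense in the period domain;
\item if $P\cap\Lambda=\ZZ v$, the orbit of $P$ under the stabilizer of $v$ is dense among the oriented positive planes containing $v$.
\end{itemize}
The second case is Ratner's theorem for the maximal connected subgroup ${\rm SO}^0(1,19)$ of ${\rm SO}^0(2,19)$. In the first case let $v$ be any primitive vector with $v^2>0$. By Eichler's criterion we may assume that $v$ lies in a hyperbolic plane summand of $\Lambda$.

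Let $N$ be the lattice with basis $A_i,B_j$, squares $-2$, and the products in (i). It has signature $(1,5)$. By Nikulin's embedding theorem, it embeds primitively in the complementary unimodular lattice of signature $(2,18)$. Choose a very general positive vector $w\perp v,N$, and let $S_0$ have period plane $\langle v,w\rangle$. Then ${\rm Pic}\,S_0=N$.

We have $D^2=6$. A nonzero class $\sum a_iA_i+\sum b_jB_j$ orthogonal to $D$ has $\sum a_i=-\sum b_j$, so its square is
$$-2\Big(\sum a_i^2+\sum b_j^2+\big(\sum a_i\big)^2\Big)\le-4.$$
After changing the marking by a sign and by reflections, $D$ is thus ample. The six basis classes have square $-2$ and degree $1$, so they are smooth rational curves. This proves (i).

The $\gamma_i$ are independent, so their periods give a submersion from the Kuranishi space to $\CC^3$ that vanishes at $0$. Hence $0$ lies inside the triangle of periods for an open set of $t$ accumulating at $0$. On the planes $\langle v,w'\rangle$ with $w'\perp v$, the three periods are proportional to the real numbers $w'\cdot\gamma_i$. These take both signs for an open set of $w'$ accumulating at $w$. In either case, density of the orbit and the Torelli theorem give (ii). \BOX

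A {\it passage} is a triple $(C^-,C,C^+)$ of components of $D$ such that $C^-\ne C^+$ and both cross $C$. A {\it walk} is a sequence $(C_j)_{j\in\ZZ}$ whose consecutive triples are passages. Given a walk and $t$, define
$$\sigma_0=0,\qquad\sigma_{j+1}=\sigma_j+\frac1{2\pi i}\int_{C_j}\Omega_t.$$
For $t$ as in (ii), each passage occurs as $(C_{-1},C_0,C_1)$ in a walk satisfying
\begin{equation}\label{eq:balanced}
|\sigma_j|\le M|t|\quad\mbox{for all }j,
\end{equation}
with $M$ independent of $t$.

To see this, let $\lambda_i$ be the convex weights in (ii). The $\gamma_i$ are closed walks through the directed edge $A_1B_1$. Concatenate blocks, indexed by $k\in\ZZ$, in which $\gamma_i$ occurs $\lfloor(k+1)\lambda_i\rfloor-\lfloor k\lambda_i\rfloor$ times. Then insert one closed walk of bounded length through the given passage.

\medskip
\noindent{\bf Charts.} For each passage fix a coordinate $\xi$ on $C$, equal to $0$ at $C\cap C^-$ and to $\infty$ at $C\cap C^+$. For two consecutive passages, with coordinates $\xi^-$ and $\xi^+$, consider the disks $|1/\xi^-|\le5$ and $|\xi^+|\le5$. They cross at one node.

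There are coordinates $(x,y,t)$ near this cross in the total space of the family such that
\begin{itemize}
\item the disks lie on the axes of $S_0$, with $x=\xi^+$ on one and $y=1/\xi^-$ on the other;
\item $\Omega_t=c\,dx\wedge dy$ for a constant $c\neq0$.
\end{itemize}
Indeed, the cross has a Stein neighborhood. By Cartan's theorem B we may prescribe $x,y$ on the cross together with their normal derivatives, so that $\Omega_t=g\,dx\wedge dy$ with $g=c$ on the cross. Then we replace $y$ by $\int_0^y(g/c)\,dy$.

Put $m=cxy$. There are finitely many of these charts, and each is valid for $|x|,|y|<4.5$ and small $m,t$. A walk gives a sequence of charts, the $j$th being centered at $C_{j-1}\cap C_j$. We have $\Omega_t=(dx/x)\wedge dm=dm\wedge(dy/y)$. So on $1/4<|x|<4$, the transition from chart $j$ to chart $j+1$ has the form
\begin{equation}\label{eq:trans}
y'=x^{-1}\big(1+O(|m|+|t|)\big),\qquad m'=m+O(|m|^2+|t|).
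\end{equation}
From now on $|t|\le\eps^2$. The constants in $O(\cdot)$ do not depend on $\eps$, $t$, $j$ or the walk.

\begin{lemma}\label{lem:integral}
Let $\eps$ be small and let the walk satisfy (\ref{eq:balanced}). There are holomorphic functions $I_j=m+O(\eps^2)$ on the sets $\{|x|,|y|<2,\ |m|<\eps/5\}$ of the successive charts, such that $I_j=I_{j+1}$ on $\{3/4<|x|<4/3,\ |m|<\eps/6\}$.
\end{lemma}

\pf In chart $j$ consider the curve
\begin{equation}\label{eq:curve}
m=b_j+P_j(x)+Q_j(y),
\end{equation}
where $P_j,Q_j\in H^\infty(\Delta_2)$ vanish at $0$ and $\sup_j\max(|b_j|,\|P_j\|,\|Q_j\|)<\eps$. Its two ends are graphs
$$m=\alpha_j(x)=b_j+P_j(x)+O(\eps^2),\qquad m=\beta_j(y)=b_j+Q_j(y)+O(\eps^2),$$
over $1/4<|x|<2$ and $1/4<|y|<2$ respectively.

By (\ref{eq:trans}), the graph of $\alpha_j$ appears in chart $j+1$ as the graph of a function
$$\tilde\beta_j(y')=\alpha_j(1/y')+O(\eps^2),\qquad 0.6<|y'|<3.5.$$
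In the same way, the graph of $\beta_{j+1}$ appears in chart $j$ as the graph of $\tilde\alpha_{j+1}(x)=\beta_{j+1}(1/x)+O(\eps^2)$.

Let $\langle\cdot\rangle$ denote the constant term of a Laurent series and $[\cdot]_+$ its part of positive degree. The forms $-m\,dx/x=-cy\,dx$ and $m\,dy/y=cx\,dy$ are primitives of $\Omega_t$. Apply Stokes' theorem to the curve (\ref{eq:curve}), and to a sphere homologous to $C_j$ made of one disk in each of two charts. This gives
\begin{equation}\label{eq:stokes}
\langle\alpha_j\rangle=\langle\beta_j\rangle,\qquad
\langle\tilde\beta_j\rangle-\langle\alpha_j\rangle=\langle\beta_{j+1}\rangle-\langle\tilde\alpha_{j+1}\rangle=\sigma_{j+1}-\sigma_j.
\end{equation}

For a parameter $|I|<\eps/2$, consider the holomorphic map sending $(b_j,P_j,Q_j)_{j\in\ZZ}$ to
$$\Big(b_j+I+\sigma_j-\langle\alpha_j\rangle,\ \ P_j+[\tilde\alpha_{j+1}-\alpha_j]_+,\ \ Q_j+[\tilde\beta_{j-1}-\beta_j]_+\Big)_{j\in\ZZ}.$$
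By (\ref{eq:balanced}) and the estimates above, each entry equals $(I,0,0)+O(\eps^2)$ in the supremum norm. By the Cauchy estimates, the map is a contraction of the ball of radius $3\eps/4$. It has a fixed point, which depends holomorphically on $I$.

At the fixed point, $d=\alpha_j-\tilde\alpha_{j+1}$ and $d'=\tilde\beta_j-\beta_{j+1}$ have no terms of positive degree. By (\ref{eq:stokes}) they have no constant term either. They therefore extend holomorphically outside the circle of radius $0.6$ and vanish at infinity. Let $\nu,\nu'$ be their maximum moduli on the circle of radius $2/3$.

Both functions measure the distance between the same two graphs. So (\ref{eq:trans}) and the Schwarz lemma give
$$\nu\le(1+O(\eps))\max_{|y'|\ge1.4}|d'|\le\nu'/2.$$
By symmetry $\nu'\le\nu/2$. Hence $d=d'=0$, and consecutive curves match.

The right side of (\ref{eq:curve}) is now $I+O(\eps^2)$, holomorphically in $I$. Solving this equation for $I$ defines $I_j$. \BOX

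Glue the sets $\{|x|,|y|<1.3,\ |I_j|<\eps/8\}$, each to the next, by the transitions (\ref{eq:trans}). The result is a surface with a local biholomorphism to $S_t$ and a holomorphic function $I$.

The Hamiltonian field of $I$ is complete. Indeed, it preserves $I$, it is bounded uniformly in $j$ on these sets, and every point lies in some chart with $|x|,|y|\le1.1$. Flowing a small transversal parametrized by $I$ gives a symplectically admissible strip. Therefore:

\begin{quote}
$(*)$ Each point $q$ of chart $0$ with $|x|,|y|<1.3$, $|m|<\eps/10$ and $dI_0\ne0$ lies on a strip with direction $\ker dI_0$. In each successive chart, $m=m(q)+O(\eps^2)$ on this strip.
\end{quote}

\noindent{\bf End of the proof of proposition \ref{prop:K3}.} We work in the symplectic setting and write $G=G(S\setminus F)$. Fix $\eps$ small in terms of $|F|$. Then identify $S$ with $S_t$ as in lemma \ref{lem:model}, for $t$ small in terms of $\eps$.

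Proposition \ref{prop:disk} applies in the following form: if an embedded disk in $S$ has its boundary in $G$, then all its points outside $F$ lie in $G$. To see this, move the disk off $F$ while keeping the chosen point fixed.

For each component $C$, take two passages $(C^-,C,C^+)$ and $(C^-,C,\tilde C^+)$. We may assume that their coordinates were chosen with $\xi(C\cap\tilde C^+)=10$ and $\tilde\xi=\xi/(1-\xi/10)$. Extend both passages to walks satisfying (\ref{eq:balanced}), and let $I_0,\tilde I_0$ be the resulting functions.

Consider the connected set $Z=\{0.9<|x|<1.1,\ |m|<\eps/20\}$ in chart $0$ of the first walk. Comparing the two expressions for $\Omega_t$, we find on $Z$ that
$$I_0=m+O(\eps^2),\qquad\tilde I_0=\tilde m+O(\eps^2)=(1-x/10)\,m+O(\eps^2).$$
Thus $\tilde I_0$ is not constant on the curve $I_0=\eps/40$, and $dI_0\wedge d\tilde I_0\not\equiv0$.

Let ${\cal M}$ be the set of values of $m$ at points of $F$, taken over all the charts. It has $O(|F|)$ elements. Let $Z'\subset Z$ be the open set where both $m$ and $(1-x/10)m$ have distance more than $K\eps^2$ from ${\cal M}$, with $K$ a large constant. The two strips given by $(*)$ at a point of $Z'$ avoid $F$. So $Z'\subset G$ by corollary \ref{cor:thin}.

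For fixed $x$, only $O(|F|)$ disks of radius $O(\eps^2)$ have been removed from the $m$-plane. Some circle $|m|=\varrho$ with $\eps/40<\varrho<\eps/20$ therefore lies in $Z'$. Filling these circles gives
$$\{0.9<|x|<1.1,\ |m|\le\eps/40\}\subset G\cup F.$$
Next fill the disks $y={\rm const}$ in chart $0$ and $x={\rm const}$ in chart $1$ whose boundaries lie in this set and avoid $F$. Doing this for all six components, we see that $G\cup F$ contains all points of $S_t$ within distance $c_0\eps$ of $D$, where $c_0>0$ does not depend on $t$.

Since $S_0\setminus D$ is affine, for small $t$ there is a smooth strictly plurisubharmonic function $u$ near the closure of $Y=S\setminus(G\cup F)$. Add to $u$ small logarithmic poles at the points of $F$, cut off so that it stays strictly plurisubharmonic.

If $Y$ is not empty, then $u|_Y$ attains its maximum at some point $q$. The zero set of the Levi polynomial of $u$ at $q$ contains a small embedded disk through $q$ on whose boundary $u>u(q)$. This boundary lies in $G$, so $q\in G$, a contradiction. Hence $G=S\setminus F$. Symplectically complete lines are also complete in the \'etale setting, so both assertions are proved. \BOX

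\section{The main theorems}

Theorem \ref{thm:2} follows from proposition \ref{prop:K3} and theorem \ref{thm:runge}. Theorem \ref{thm:1} is contained in the next statement, whose range is that of \cite[theorem 4.6]{BL} with no condition on K3 surfaces. We write $\kappa$ for the Kodaira dimension and $a$ for the algebraic dimension.

\begin{theorem}\label{thm:compact}
Let $X$ be a compact complex surface with $\kappa(X)<2$. Assume that $\kappa(X)\ne-\infty$ or $a(X)\ne0$. Then conditions (a)--(d) of theorem \ref{thm:1} are equivalent. They hold if $X$ is bimeromorphic to a K3 surface.
\end{theorem}

\pf The implication (d)$\Rightarrow$(c) follows from \cite{FS}, as in the proof of theorem \ref{thm:runge}. The implication (c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) is shown in \cite[section 1]{BL}.

Assume (a). By the Enriques--Kodaira classification, $X$ is an iterated blow-up of $\PP^2$, a ruled surface, a relatively minimal elliptic surface, a torus or a K3 surface. By \cite[theorems 3.1 and 3.9]{BL}, the base has genus at most one in the ruled case, and $\chi\ge0$ in the elliptic case. Propositions \ref{prop:easy} and \ref{prop:K3} give $G(X)=X$, and theorem \ref{thm:runge} gives (d). For K3 surfaces this argument did not use (a). \BOX

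For the remaining surfaces, (a) does not imply (b), as Inoue surfaces show. The other equivalences persist. The next result, and only this one, relies on the global spherical shell theorem of \cite{O2}: a minimal surface of class VII with $b_2>0$ contains a global spherical shell.

\begin{theorem}
For every compact complex surface, conditions (b), (c) and (d) are equivalent. In particular, a compact complex surface is dominable by $\CC^2$ if and only if it is the image of $\CC^2$ under a local biholomorphism.
\end{theorem}

\pf It remains to prove (b)$\Rightarrow$(d). Surfaces of general type are not dominable \cite{KO}. So we may assume that $\kappa(X)=-\infty$ and $a(X)=0$. By \cite{T} and \cite{O2}, the minimal model $X_0$ is then a Hopf, Enoki, Inoue, Inoue--Hirzebruch or intermediate surface.

In the last three cases, the universal covering of $X_0$ carries a nonconstant negative plurisubharmonic function that is pluriharmonic outside a curve (see \cite{DO} and the proof of \cite[theorem 4]{FL}). A dominating map would lift to the covering and force this function to be constant on an open set. So these cases do not occur.

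In an Enoki surface, the complement of the cycle of rational curves is an affine line bundle over an elliptic curve \cite{E}. Its universal covering satisfies the hypotheses of lemma \ref{lem:fibered}.

A Hopf surface is finitely covered by the quotient of $\CC^2\setminus\{0\}$ by a contraction $(z,w)\mapsto(\alpha z+\lambda w^k,\beta w)$. Let $\pi$ be induced by $(x,y)\mapsto(y,e^x)$. Then $\pi^{-1}(F)$ projects into finitely many cosets of a lattice, and lemma \ref{lem:fibered} applies again.

In both cases $G(X)=X$, and theorem \ref{thm:runge} gives (d). \BOX

\end{document}
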